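\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\newcommand{\al}{\boldsymbol\alpha}
\newcommand{\bb}{\boldsymbol\beta}
\newcommand{\bs}{\mathbf s}
\newcommand{\eps}{\varepsilon}
\newcommand{\tRe}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\K}{\mathscr K}
\newcommand{\sumh}{\sideset{}{^h}\sum}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[The second term in the sixth moment]{The second term in the sixth moment of automorphic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sixth moment, with a short average on the critical line, of the $L$-functions of newforms of weight $k\ge5$ for $\Gamma_1(q)$, where $q$ is prime. We show that it equals the conjectured main term, plus $q^{-1}$ times a fixed linear combination of the $q$-th Hecke eigenvalues of the cusp forms of level one, plus $o(q^{-1})$. This reduces the error term $O(q^{-1/4+\eps})$ of Chandee and Li to $O(q^{-57/64})$ for every prime, and to $O(q^{-1})$ in mean square. For the shifted moment we prove that the exponent $1$ is best possible.
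\end{abstract}

\maketitle

\section{Introduction}

The conjectures of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} give the full main term for the integral moments of a family of $L$-functions. They are known only for small moments, and it is rarer still to know what comes after the main term. The model result is Motohashi's formula \cite{Mo} for the fourth moment of $\zeta(s)$. It expresses the error term as a sum over the automorphic forms for $SL_2(\mathbb Z)$, and leads to both upper and lower bounds for it.

Sixth moments have been evaluated only in large families. Conrey, Iwaniec and Soundararajan \cite{CIS} treated Dirichlet $L$-functions, averaged over the characters, the modulus and a short piece of the critical line. The last average was removed by Chandee, Li, Matom\"aki and Radziwi\l\l{} \cite{CLMR}. The error terms in these works save a small power of the size of the family.

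This paper concerns a family on $GL(2)$. Fix an integer $k\geq 5$ and let $q$ be prime. For a character $\chi \bmod q$, let $\mathcal H_\chi$ be the set of newforms in $S_k(\Gamma_0(q),\chi)$ with first coefficient $1$. For $f\in\mathcal H_\chi$ put $L(f,s)=\sum_n\lambda_f(n)n^{-s}$ and
\[
\Lambda(f,\tfrac12+s)=\Big(\frac q{4\pi^2}\Big)^{s/2}\Gamma(\tfrac k2+s)L(f,\tfrac12+s).
\]
Then $\Lambda(f,\frac12+s)=\epsilon_f\Lambda(\bar f,\frac12-s)$, where $\epsilon_f\epsilon_{\bar f}=1$. We write
\[
\langle X_f\rangle=\frac2{\phi(q)}\sum_{\substack{\chi\bmod q\\ \chi(-1)=(-1)^k}}\ \sumh_{f\in\mathcal H_\chi}X_f,\qquad
\sumh_{f\in\mathcal H_\chi}X_f=\frac{\Gamma(k-1)}{(4\pi)^{k-1}}\sum_{f\in\mathcal H_\chi}\frac{X_f}{\|f\|^2},
\]
where the Petersson norm is taken over $\Gamma_0(q)\backslash\mathbb H$. The family has $\asymp q^2$ members, so square-root cancellation corresponds to an error of size $q^{-1}$.

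Using the large sieve of Iwaniec and Xiaoqing Li \cite{IL}, Djankovi\'c \cite{Dj} showed that $\langle|L(f,\frac12)|^6\rangle\ll q^\eps$. Stucky \cite{St} sharpened this to $(\log q)^9$, and Chandee and Xiannan Li \cite{CL8} proved the bound $q^\eps$ for the eighth moment. Our starting point is the paper \cite{CL} of Chandee and Li. For odd $k\ge5$ they evaluated
\[
\mathcal M_6(q)=\Big\langle\int_{-\infty}^\infty|\Lambda(f,\tfrac12+it)|^6\,dt\Big\rangle
\]
and its shifted version with an error $O(q^{-1/4+\eps})$. We know of no later improvement of this error term. The conjecture stated in \cite[Conjecture 2.4]{CL} would give $O(q^{-1/2+\eps})$.

We determine $\mathcal M_6(q)$ up to $o(q^{-1})$. Let $\mathcal B$ be the set of normalized Hecke cusp forms $u$ for $SL_2(\mathbb Z)$, holomorphic or Maass. Let $t_u>1$ denote the weight or the spectral parameter of $u$, and let $\lambda_u(n)$ be its Hecke eigenvalues. Let $0\le\theta\le 7/64$ be such that $|\lambda_u(n)|\le d(n)n^\theta$ for all $u$ and $n$. By Deligne and Kim--Sarnak \cite{KS} we may take $\theta=7/64$, and the Ramanujan conjecture asserts that $\theta=0$ is admissible.

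\begin{thm}\label{thm:main}
Let $k\ge5$. There are a polynomial $P$ of degree $9$, with leading coefficient
\[
\frac{42}{9!\,\zeta(3)}\int_{-\infty}^\infty|\Gamma(\tfrac k2+it)|^6\,dt,
\]
and constants $C_u$ with $\sum_{u\in\mathcal B}|C_u|<\infty$, all depending only on $k$, such that as $q\to\infty$ through the primes,
\[
\mathcal M_6(q)=P(\log q)+\frac1q\sum_{u\in\mathcal B}C_u\lambda_u(q)+o\Big(\frac1q\Big).
\]
In particular $\mathcal M_6(q)=P(\log q)+O(q^{-1+\theta})$. Moreover, unconditionally,
\[
\lim_{Q\to\infty}\frac1{\pi(Q)}\sum_{q\le Q}q^2\,|\mathcal M_6(q)-P(\log q)|^2=\sum_{u\in\mathcal B}|C_u|^2 .
\]
\end{thm}

This is the case of zero shifts of Theorem \ref{thm:shift} below. In Theorem \ref{thm:omega} we show that the term of size $q^{-1}$ in the shifted moment is really present. For instance, on every fixed line $\tRe s=\sigma\ne\frac12$ close enough to the critical line, the error has root mean square $\asymp q^{-1}$. Also, no error $O(q^{-\gamma})$ with $\gamma>1$ can hold in the range of shifts considered in \cite{CL}.

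We point out what is not proved. The factor $q^\theta$ comes only from the size of $\lambda_u(q)$, and we cannot remove it for an individual prime. We do not show that some $C_u$ is non-zero when all the shifts are exactly zero. As in \cite{CL}, the integration over $t$ is essential to the method.

\subsection{Outline of the paper}
Sections \ref{sec:afe} and \ref{sec:setup} reduce the moment to sums of Kloosterman sums of modulus about $q^{3/2}$. The average over $\chi$ lowers the modulus to $c\asymp q^{1/2}$. This mechanism is due to Iwaniec and Li \cite{IL} and to Chandee and Li \cite[Lemma 5.3]{CL}. In Section \ref{sec:off} we carry it out as an exact identity, keeping together all the terms that arise from the Hecke relations. The result is an additive convolution modulo $c$ of Fourier coefficients of two Eisenstein series on $GL(3)$.

In this form, the Voronoi formula turns the convolution into classical Kloosterman sums. The off-diagonal terms become, roughly,
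\[
\frac1q\sum_{m,n\in\mathbb Z}\ \sum_{c\ge1}\frac{S(q,m+n;c)}c\,\Phi_{m,n}\Big(\frac{\sqrt q}c\Big),
\]
where $\Phi_{m,n}$ does not depend on $q$ and the index $0$ stands for a polar term; see Section \ref{sec:applyV}. The term $m=n=0$ gives the off-diagonal main terms, which are computed in Section \ref{sec:polar}.

The other terms are estimated in \cite{CL} one modulus at a time. In Section \ref{sec:dual} we instead sum over $c$ with the Kuznetsov formula of level one. This follows the pattern of Motohashi's formula and of spectral reciprocity formulae such as that of Blomer and Khan \cite{BK}. The proof is completed in Section \ref{sec:concl}. In Section \ref{sec:omega} we show that the off-diagonal terms have a bias modulo $3$ or $5$ which the continuous spectrum is too small to explain, so that cusp forms must contribute. The Voronoi formula that we need is proved in Appendix \ref{sec:voronoi}.

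\section{Notation and the shifted moment}\label{sec:notation}

Let $\al=(\alpha_1,\alpha_2,\alpha_3)$ and $\bb=(\beta_1,\beta_2,\beta_3)$. We write $\al+s=(\alpha_1+s,\alpha_2+s,\alpha_3+s)$ and
\[
[\al]=\alpha_1+\alpha_2+\alpha_3,\qquad \delta=\delta(\al,\bb)=\tfrac12([\al]-[\bb]).
\]
The shifted moment is
\[
\mathcal M(q;\al,\bb)=\Big\langle\int_{-\infty}^\infty\prod_{j=1}^3\Lambda(f,\tfrac12+\alpha_j+it)\Lambda(\bar f,\tfrac12-\beta_j-it)\,dt\Big\rangle .
\]

We fix $\varrho>0$, small enough in terms of $k$, and let $\mathbb D$ be the polydisc $|\alpha_j|,|\beta_j|\le\varrho$. From now on $\eps$ is a positive constant of size $O_k(\varrho)$, not the same at each occurrence, and $A$ is an arbitrarily large constant. Implied constants may depend on $k$, $\varrho$, $A$ and the order of a derivative. We put $e(x)=e^{2\pi ix}$, $D_x=x\,\partial/\partial x$, $\tilde\varphi(s)=\int_0^\infty\varphi(x)x^{s-1}dx$ and $\tau_t(n)=\sum_{ab=n}(a/b)^{it}$.

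We call the shifts \emph{generic} if their six absolute values are $2\varrho,3\varrho,\dots,7\varrho$ in some order. Generic shifts are separated from each other. Our expansions are proved for generic shifts. When the function being expanded is holomorphic, Cauchy's integral formula then gives an expansion of the same shape on $\mathbb D$, with holomorphic coefficients and the same bounds.

Let $s_\lambda$ denote the Schur polynomials; see \cite[Chapter I]{Mac} for the identities we use. Define $A_{\al}(a,m)$, multiplicatively in the pair $(a,m)$, by
\[
A_{\al}(p^i,p^j)=s_{(i+j,i,0)}(p^{-\alpha_1},p^{-\alpha_2},p^{-\alpha_3}).
\]
Thus $A_{\al}(a,m)\ll(am)^\eps$.

\begin{lemma}\label{lem:cauchy}
For $\tRe s$ large and $f\in\mathcal H_\chi$,
\begin{align*}
\prod_{j=1}^3L(f,s+\alpha_j)&=\sum_{a,m\ge1}\frac{A_{\al}(a,m)\chi(a)\lambda_f(m)}{(a^2m)^s},\\
\sum_{a,m\ge1}\frac{A_{\al}(a,m)A_{-\bb}(a,m)}{(a^2m)^s}&=\frac{\prod_{i,j}\zeta(s+\alpha_i-\beta_j)}{\zeta(3s+2\delta)}.
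\end{align*}
\end{lemma}

\begin{proof}
Apply Cauchy's identity $\sum_\lambda s_\lambda(x)s_\lambda(y)=\prod_{i,j}(1-x_iy_j)^{-1}$ at each prime. In the first case $y$ is the pair of Satake parameters of $f$, and $s_{(i+j,i)}(y)=\chi(p)^i\lambda_f(p^j)$. In the second case $x$ and $y$ are triples, and the restriction to $\lambda_3=0$ multiplies the sum by $1-x_1x_2x_3y_1y_2y_3$.
\end{proof}

Put
\begin{align*}
\mathcal G(\al,\bb)&=\int_{-\infty}^\infty\prod_{j=1}^3\Gamma(\tfrac k2+\alpha_j+it)\Gamma(\tfrac k2-\beta_j-it)\,dt,\\
T(q;\al,\bb)&=\Big(\frac q{4\pi^2}\Big)^{\delta}\,\frac{\prod_{i,j}\zeta(1+\alpha_i-\beta_j)}{\zeta(3+2\delta)}\,\mathcal G(\al,\bb),\\
\mathcal T(q;\al,\bb)&=\sum_{\pi\in S_6/(S_3\times S_3)}T(q;\pi(\al,\bb)).
\end{align*}
The last sum runs over the twenty ways of dividing the six shifts into a first and a second triple. By \cite[Section 2.5]{CFKRS} the poles cancel, so $\mathcal T$ is holomorphic when all shifts are less than $1/10$ in absolute value. Its value $\mathcal T(q;0,0)$ is the polynomial $P(\log q)$ of Theorem \ref{thm:main}.

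\begin{thm}\label{thm:shift}
Let $k\ge5$. For all primes $q$ and all $(\al,\bb)\in\mathbb D$,
\begin{multline*}
\mathcal M(q;\al,\bb)=\mathcal T(q;\al,\bb)+\frac1q\sum_{u\in\mathcal B}C_u(\al,\bb)\lambda_u(q)\\
+\frac1q\int_{-\infty}^\infty C(t;\al,\bb)q^{it}\,dt+O(q^{-3/2}).
\end{multline*}
The coefficients do not depend on $q$, the $C_u(\al,\bb)$ are holomorphic, and
\[
\sum_{u\in\mathcal B}|C_u(\al,\bb)|\,t_u^\varrho+\int_{-\infty}^\infty|C(t;\al,\bb)|\,dt\ll1 .
\]
\end{thm}

\begin{thm}\label{thm:omega}
Let $k\ge5$, let $\bs=(s,s,s)$, and put $\mathcal E(q,s)=\mathcal M(q;\bs,-\bs)-\mathcal T(q;\bs,-\bs)$. There is $s_0>0$ such that for each complex $s$ with $0<|s|<s_0$, the limit
\[
\lim_{Q\to\infty}\frac1{\pi(Q)}\sum_{q\le Q}q^2|\mathcal E(q,s)|^2
\]
exists and is finite and positive. Further, there is no $\gamma>1$ such that $\mathcal E(q,s)\ll q^{-\gamma}$ for all large primes $q$ and all $|s|\le1/\log q$.
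\end{thm}

\begin{remark}
The main term in \cite[Theorem 2.5]{CL} is built from the second series in Lemma \ref{lem:cauchy}, with the extra condition $q\nmid a$. It therefore differs from $\mathcal T$ by $O(q^{-2+\eps})$. The lemma also shows that the arithmetic factor is $\prod_p(1-p^{-3})$. The closed form for $C_p$ in (1.4) of the arXiv version of \cite{CL} does not agree with the Euler product from which it is derived, and should read $1-p^{-3}$.
\end{remark}

\section{Approximate functional equation}\label{sec:afe}

Let $W_{\al}$ be the function with Mellin transform $\tilde W_{\al}(s)=\prod_j(2\pi)^{-s-\alpha_j}\Gamma(\frac k2+s+\alpha_j)$. Shifting contours gives
\begin{equation}\label{eq:W}
D_\xi^jW_{\al}(\xi)\ll\xi^{k/2-\eps}(1+\xi)^{-A}.
\end{equation}
Define
\[
\Theta_{f,\al}(N)=\sum_{a,m\ge1}\frac{A_{\al}(a,m)\chi(a)\lambda_f(m)}{a\sqrt m}W_{\al}\Big(\frac{a^2m}N\Big),\qquad
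\mathscr S(N)=\big\langle\Theta_{f,\al}(N)\Theta_{\bar f,-\bb}(N)\big\rangle .
\]

\begin{lemma}\label{lem:afe}
We have $\mathcal M(q;\al,\bb)=I(\al,\bb)+I(\bb,\al)$, where
\[
I(\al,\bb)=2\pi q^\delta\int_0^{q^{3/2}}\mathscr S(N)\,\frac{dN}N .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cauchy}, the function $h_{f,\al}(y)=q^{[\al]/2}\Theta_{f,\al}(q^{3/2}/y)$ has Mellin transform $\prod_j\Lambda(f,\frac12+s+\alpha_j)$. By Parseval's formula, the integral over $t$ in $\mathcal M$ equals $2\pi\int_0^\infty h_{f,\al}(y)h_{\bar f,-\bb}(y)\,dy/y$. The range $y\ge1$ gives $I(\al,\bb)$. The functional equation says that $h_{f,\al}(1/y)=\epsilon_f^3h_{\bar f,-\al}(y)$, so the range $y\le1$ gives $I(\bb,\al)$.
\end{proof}

\section{Setup for the proof of Theorem \ref{thm:shift} and the diagonal terms}\label{sec:setup}

We write
\[
\mathcal W(a,m,b,n)=\frac{A_{\al}(a,m)A_{-\bb}(b,n)}{ab\sqrt{mn}}W_{\al}\Big(\frac{a^2m}N\Big)W_{-\bb}\Big(\frac{b^2n}N\Big).
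\]

\begin{lemma}\label{lem:petersson}
For $0<N\le q^{3/2}$ we have $\mathscr S(N)=\mathscr D(N)+\mathscr O(N)+O(q^{-2}N^{1/5})$, where $\mathscr D(N)=\sum_{a,m}\mathcal W(a,m,a,m)$ and
\[
\mathscr O(N)=2\pi\sum_{a,m,b,n}\mathcal W(a,m,b,n)\sum_{C,x}\frac{(i\sgn C)^{-k}}{|C|}\,e\Big(\frac{nx+m\bar x}C\Big)J_{k-1}\Big(\frac{4\pi\sqrt{mn}}{|C|}\Big).
\]
Here $C$ runs over the non-zero integers and $x$ over the reduced classes modulo $C$, subject to $bC\equiv0$ and $b\bar x\equiv a\pmod q$.
\end{lemma}

\begin{proof}
First we complete $\mathcal H_\chi$ to an orthogonal basis. Oldforms occur only when $\chi$ is principal. Each eigenform $f$ of level one and weight $k$ then gives two orthogonal forms with $\|\cdot\|^2\asymp q$, whose coefficients are $\lambda_f(m)$ and $\sqrt q\,\lambda_f(m/q)-\rho_f\lambda_f(m)$, where $\rho_f\ll q^{-1/2}$. For these forms the first series in Lemma \ref{lem:cauchy} equals $\prod_jL(f,s+\alpha_j)$ times a factor at $q$ which is bounded for $\tRe s\ge3/5$. So the corresponding sums $\Theta$ are $O(N^{1/10})$, and adding the oldforms changes $\mathscr S(N)$ by $O(q^{-2}N^{1/5})$.

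For the full basis, Petersson's formula \cite[Proposition 14.5]{IK} reads
\[
\sumh_f\lambda_f(m)\overline{\lambda_f(n)}=\mathbf 1_{m=n}+2\pi i^{-k}\sum_{\substack{C>0\\q\mid C}}\frac1C\ \sumstar_{x\bmod C}\chi(x)e\Big(\frac{nx+m\bar x}C\Big)J_{k-1}\Big(\frac{4\pi\sqrt{mn}}C\Big).
\]
Multiply by $\chi(a)\bar\chi(b)$, where $q\nmid ab$, and average over $\chi$. This imposes $a\equiv\pm b$ in the first term and $ax\equiv\pm b\pmod q$ in the second, with the weight $(\pm1)^k$. For the lower sign we replace $(C,x)$ by $(-C,-x)$. The result agrees with $\mathscr D+\mathscr O$ except in terms with $\max(a,b)\ge q/2$. By \eqref{eq:W} these contribute $\ll q^{O(1)}(N/q^2)^A$.
\end{proof}

\begin{lemma}\label{lem:diag}
We have
\[
2\pi q^\delta\int_0^{q^{3/2}}\mathscr D(N)\,\frac{dN}N=\frac1{2\pi i}\int_{(3/4)}T(q;\al+s,\bb-s)\,\frac{ds}s .
\]
\end{lemma}

\begin{proof}
By Parseval's formula, the Mellin transform of $W_{\al}W_{-\bb}$ at $2s$ equals $(2\pi)^{-1-6s-2\delta}\mathcal G(\al+s,\bb-s)$. Insert the inversion formula, sum over $a$ and $m$ by Lemma \ref{lem:cauchy}, and integrate over $N$.
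\end{proof}

\section{Setup for the off-diagonal terms}\label{sec:off}

For $c\ge1$ and any class $d\bmod c$, put $a=(c,d)$ and define a measure $\mu^{\al}_{c,d}$ on $(0,\infty)$ by
\begin{equation}\label{eq:mu}
\int\varphi\,d\mu^{\al}_{c,d}=\sum_{m\ge1}\frac{A_{\al}(a,m)}{\sqrt m}\,e\Big(\frac{m\,\overline{d/a}}{c/a}\Big)\varphi(a^2m).
\end{equation}
For $x>0$ let
\[
F_x^\pm(\xi,\eta)=i^{\mp k}W_{\al}(\xi)W_{-\bb}(\eta)\,e(\pm x(\xi+\eta))\,J_{k-1}(4\pi x\sqrt{\xi\eta}).
\]
For any integer $\ell\ge1$ we define
\begin{equation}\label{eq:K}
\K(\ell,N)=\frac{2\pi}\ell\sum_\pm\sum_{c\ge1}\frac1c\sum_{\substack{d_1,d_2\bmod c\\ d_1+d_2\equiv\mp\ell}}\iint F^\pm_{N/(c\ell)}\Big(\frac\xi N,\frac\eta N\Big)\,d\mu^{\al}_{c,d_1}(\xi)\,d\mu^{-\bb}_{c,d_2}(\eta).
\end{equation}

\begin{lemma}\label{lem:drop}
We have $\mathscr O(N)=\sum_{\nu\ge1}\K(q\nu,N)$.
\end{lemma}

\begin{proof}
The sum $\mathscr O(N)$ converges absolutely. To $(a,b,C,x)$ attach the row vectors $v_1=(0,a)$ and $v_2=(bC,b\bar x)$. This is a bijection onto the $SL_2(\mathbb Z)$-orbits of pairs of linearly independent vectors in $\mathbb Z^2$ with $v_1\equiv v_2\pmod q$.

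We now normalize $v_1-v_2$ instead of $v_1$. Each orbit contains a pair
\[
v_1=(\pm c,d+\ell),\qquad v_2=(\pm c,d),\qquad \ell=q\nu,
\]
in which the sign, the integers $c,\nu\ge1$ and the class $d\bmod c$ are uniquely determined and arbitrary. Here $a=(c,d+\ell)$ and $b=(c,d)$. Choose $\gamma_1,\gamma_2\in SL_2(\mathbb Z)$ with lower rows $v_1/a$ and $v_2/b$, and let $x_1,x_2$ be their upper left entries. Then $\gamma_2\gamma_1^{-1}=\left(\begin{smallmatrix}x&*\\ C&\bar x\end{smallmatrix}\right)$. Multiplying out, we find
\[
C=\pm\frac{c\ell}{ab},\qquad \frac xC=\pm\Big(\frac{x_2}{c/b}+\frac{b^2}{c\ell}\Big),\qquad \frac{\bar x}C=\pm\Big(-\frac{x_1}{c/a}+\frac{a^2}{c\ell}\Big).
\]
The lemma follows on putting $d_1=\mp(d+\ell)$ and $d_2=\pm d$.
\end{proof}

\section{Applying Voronoi summation}\label{sec:applyV}

We detect the congruence in \eqref{eq:K} by $c^{-1}\sum_{h\bmod c}e(h(d_1+d_2\pm\ell)/c)$ and apply Theorem \ref{thm:voronoi} in each of $\xi$ and $\eta$. We then group the classes $h$ by $g=(h,c)$ and write $gc$ in place of $c$. The sum over $h$ becomes the Kloosterman sum $S(\pm\ell,m+n;c)$. For the lower sign we replace $(m,n)$ by $(-m,-n)$. With the kernels $K^{g,m}_{\al}$ of Appendix \ref{sec:voronoi}, this gives
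\begin{multline}\label{eq:dual}
\K(\ell,N)=\frac{2\pi}\ell\sum_{g,c\ge1}\sum_{m,n\in\mathbb Z}\frac{S(\ell,m+n;c)}{(gc)^{1+2\delta}}\\
\times\sum_\pm\iint F^\pm_{N/(gc\ell)}(\xi,\eta)K_{\al}^{g,\pm m}\Big(\frac{N\xi}{gc^3}\Big)K_{-\bb}^{g,\pm n}\Big(\frac{N\eta}{gc^3}\Big)\frac{d\xi\,d\eta}{\xi\eta}.
\end{multline}
Let $\K_0(\ell,N)$ be the contribution of $m=n=0$, and let $\K_1=\K-\K_0$. Both are holomorphic in the shifts. The next two propositions evaluate them.

\begin{prop}\label{prop:polar}
Let $\pi_{ij}$ exchange the $i$-th entry of the first triple with the $j$-th entry of the second. For generic shifts,
\[
2\pi q^\delta\int_0^{q^{3/2}}\sum_{\nu\ge1}\K_0(q\nu,N)\frac{dN}N=\sum_{i,j=1}^3\frac1{2\pi i}\int_{(3/4)}T(q;\pi_{ij}(\al+s,\bb-s))\frac{ds}s+O(q^{-2}).
\]
\end{prop}

\begin{prop}\label{prop:dual}
Let $(\al,\bb)\in\mathbb D$ and $y\ge1$. There are coefficients $b_u(y)$ and $b(t;y)$, depending on the shifts but not on $\ell$, such that for all integers $\ell\ge1$,
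\[
\ell^{1+\delta}\K_1\Big(\ell,\frac{\ell^{3/2}}y\Big)=\sum_{u\in\mathcal B}b_u(y)\lambda_u(\ell)+\int_{-\infty}^\infty b(t;y)\tau_t(\ell)\,dt+O((\ell y)^{-A}).
\]
The $b_u(y)$ are holomorphic in the shifts, and
\[
\sum_{u\in\mathcal B}|b_u(y)|\,t_u^\varrho\ll y^{1-\frac{2k}3+\eps},\qquad\int_{-\infty}^\infty|b(t;y)|(1+|t|)^{1/2}dt\ll y^{\frac56-\frac{2k}3+\eps}.
\]
\end{prop}

\section{Proof of Proposition \ref{prop:polar}}\label{sec:polar}

By \eqref{eq:K0}, $\K_0$ is a sum of nine terms indexed by $(i,j)$. By symmetry it suffices to treat $i=j=1$. With $\varpi=\alpha_1-\beta_1$, this term is
\begin{equation}\label{eq:term11}
\frac{2\pi}\ell Z_1(\al)Z_1(-\bb)\sum_{g,c\ge1}\frac{S(\ell,0;c)\sigma_1(g;\al)\sigma_1(g;-\bb)}{(gc)^{1+2\delta}}\Big(\frac N{gc^3}\Big)^{1-\varpi}H\Big(\frac N{gc\ell}\Big),
\end{equation}
where
\[
H(x)=\sum_\pm\iint F_x^\pm(\xi,\eta)\,\xi^{\frac12-\alpha_1}\eta^{\frac12+\beta_1}\frac{d\xi\,d\eta}{\xi\eta}.
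\]
Throughout this section $w=2s+\varpi-1$ and $\tRe s=3/4$.

\begin{lemma}\label{lem:H}
We have $H(x)=\frac1{2\pi i}\int\hat H(w)x^w\,dw$, where, with $\mathcal X_0(s)=\zeta(s)/\zeta(1-s)$,
\[
\hat H(w)=\mathcal X_0(-w)\,(2\pi)^{-2-2(\delta-\varpi+s)}\,\mathcal G(\pi_{11}(\al+s,\bb-s)).
\]
\end{lemma}

\begin{proof}
As in \cite{IL} and \cite[Lemma 7.2]{CL}, we separate the variables by a Bessel identity. Weber's second exponential integral \cite[\S13.31]{Wa} gives
\begin{multline*}
i^{\mp k}e(\pm x(\xi+\eta))J_{k-1}(4\pi x\sqrt{\xi\eta})\\
=\lim_{\epsilon\to0^+}\frac{2\pi}x\int_0^\infty e^{-\epsilon v}e\Big(\mp\frac vx\Big)J_{k-1}(4\pi\sqrt{\xi v})J_{k-1}(4\pi\sqrt{\eta v})\,dv,
\end{multline*}
boundedly in $\xi$ and $\eta$. Put $B_{\al}(v)=\int_0^\infty W_{\al}(\xi)\xi^{1/2-\alpha_1}J_{k-1}(4\pi\sqrt{\xi v})\,d\xi/\xi$. The Mellin transform of $J_{k-1}(4\pi\sqrt v)$ at $z$ is $(2\pi)^{-2z}\Gamma(\frac{k-1}2+z)/\Gamma(\frac{k+1}2-z)$. Its denominator cancels one factor of $\tilde W_{\al}(\frac12-\alpha_1-z)$, so
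\[
\tilde B_{\al}(z)=(2\pi)^{z-\frac32+3\alpha_1-[\al]}\,\Gamma(\tfrac{k-1}2+z)\prod_{j=2,3}\Gamma(\tfrac{k+1}2-z+\alpha_j-\alpha_1).
\]
In particular $D_v^jB_{\al}(v)\ll\min(v^2,v^{-2})$. Hence
\[
H(x)=\frac{2\pi}x\int_0^\infty2\cos\Big(\frac{2\pi v}x\Big)B_{\al}(v)B_{-\bb}(v)\,dv .
\]
The Mellin transform of $2\cos2\pi v$ at $1+w$ is $\mathcal X_0(-w)$, which is holomorphic for $\tRe w>-1$. So the stated representation holds with
\[
\hat H(w)=2\pi\mathcal X_0(-w)\int_0^\infty B_{\al}(v)B_{-\bb}(v)v^{-w}\frac{dv}v .
\]
By Parseval's formula this equals
\[
\mathcal X_0(-w)\int_{-\infty}^\infty\tilde B_{\al}(\tfrac12-s-\alpha_1-it)\tilde B_{-\bb}(\tfrac12-s+\beta_1+it)\,dt,
\]
which is the expression in the lemma.
\end{proof}

Insert Lemma \ref{lem:H} in \eqref{eq:term11} with $\ell=q\nu$, sum over $\nu$ and integrate over $N$. Everything converges absolutely. With $\omega=3+2(\delta-\varpi+s)$, the contribution to the left side of the proposition is
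\begin{multline}\label{eq:11}
\frac{4\pi^2Z_1(\al)Z_1(-\bb)}{2\pi i}\int_{(3/4)}q^{\delta-\varpi+s}\hat H(w)\\
\times\sum_{g\ge1}\frac{\sigma_1(g;\al)\sigma_1(g;-\bb)}{g^{1+2\delta+2s}}\sum_{\nu,c\ge1}\frac{S(q\nu,0;c)}{\nu^{1+w}c^{\omega}}\,\frac{ds}s .
\end{multline}
By Ramanujan's identity for a product of two divisor functions, the sum over $g$ is
\[
\zeta(w+\omega)^{-1}\prod_{i,j\in\{2,3\}}\zeta(1+2s+\alpha_i-\beta_j).
\]
Since $\sum_cS(\ell,0;c)c^{-\omega}=\zeta(\omega)^{-1}\sum_{d\mid\ell}d^{1-\omega}$, the sum over $\nu$ and $c$ is
\[
\frac{\zeta(1+w)\zeta(w+\omega)}{\zeta(\omega)}\big(1+q^{1-\omega}-q^{-w-\omega}\big).
\]
Replacing the last bracket by $1$ changes \eqref{eq:11} by $O(q^{-2})$. The factors $\zeta(w+\omega)$ cancel, and $\mathcal X_0(-w)\zeta(1+w)=\zeta(1-2s-\alpha_1+\beta_1)$. Together with the four factors in $Z_1(\al)Z_1(-\bb)$, we now have the nine zeta factors of $T(q;\pi_{11}(\al+s,\bb-s))$. The value of $\delta$ at these shifts is $\delta-\varpi+s$, so the denominator $\zeta(\omega)$ and the powers of $q$ and $2\pi$ also agree. This proves the proposition. \qed

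\section{Proof of Proposition \ref{prop:dual}}\label{sec:dual}

We may assume that the shifts are generic. Given $g\geq 1$ and $(m,n)\ne(0,0)$, put
\[
z=g^2y^2,\qquad M=\max(|m|,|n|),\qquad R=zM,\qquad r=m+n,
\]
and
\[
\Phi(x)=\Phi_{g,m,n}(x)=x^{2\delta}\sum_\pm\iint F_x^\pm(\xi,\eta)K_{\al}^{g,\pm m}(zx^3\xi)K_{-\bb}^{g,\pm n}(zx^3\eta)\frac{d\xi\,d\eta}{\xi\eta}.
\]
This function does not depend on $\ell$. By \eqref{eq:dual},
\begin{equation}\label{eq:K1}
\ell^{1+\delta}\K_1\Big(\ell,\frac{\ell^{3/2}}y\Big)=2\pi y^{2\delta}\sum_{g,c\ge1}\ \sum_{(m,n)\ne(0,0)}\frac{S(\ell,r;c)}{gc}\,\Phi_{g,m,n}\Big(\frac{\sqrt{\ell/z}}c\Big).
\end{equation}
When $r\ne0$ we also use the variable $X=4\pi x\sqrt{z|r|}$, which equals $4\pi\sqrt{\ell|r|}/c$ in \eqref{eq:K1}.

\subsection{The function $\Phi$}
Any product of $j$ of the operators $D_x,D_\xi,D_\eta$, applied to $F_x^\pm$, gives a function which is
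\begin{equation}\label{eq:F}
\ll(1+x)^j(\xi\eta)^{k/2-\eps}\min\big(1,(x\sqrt{\xi\eta})^{k-1}\big)(1+\xi+\eta)^{-A}.
\end{equation}
Rescaling $\xi$ and $\eta$ by $x^3$ shows that $D_x$ acts on $\Phi$ by applying $D_x-3D_\xi-3D_\eta$ to $x^{2\delta}F_x^\pm$. By \eqref{eq:K0} and Lemma \ref{lem:kernel}, whether or not $n=0$,
\begin{equation}\label{eq:Ktriv}
K_{-\bb}^{g,\pm n}(zx^3\eta)\ll(zx^3\eta)^{1/2}\big(R(x+x^{-1})(\eta+\eta^{-1})\big)^\eps,
\end{equation}
and likewise for the other kernel. In the next two proofs we assume, by symmetry, that $|m|=M$.

\begin{lemma}\label{lem:small}
For $x\le2$ and $j\ge0$,
\[
D_x^j\Phi(x)\ll\frac{x^{k-1}}M\,\frac{Rx^3}{(1+Rx^3)^k}\Big(\frac Rx\Big)^\eps .
\]
\end{lemma}

\begin{proof}
Write the integral over $\xi$ by \eqref{eq:mellinK}, on the line $\sigma=\frac12-\eps$ if $Rx^3\le1$ and on $\sigma=\frac12-k+\eps$ otherwise. This is allowed by \eqref{eq:F}. It gives the factor $x^{k-1}M^{-1/2}(Rx^3)^\sigma R^\eps$. For the integral over $\eta$ use \eqref{eq:Ktriv} and $z=R/M$.
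\end{proof}

\begin{lemma}\label{lem:large}
For $x\ge\frac12$,
\[
\Phi(x)=\kappa J_9(X)+X^{-3/2}(\kappa_+e^{iX}+\kappa_-e^{-iX})+E(x),
\]
where the first two terms are absent unless $r>0$. The numbers $\kappa,\kappa_\pm$ do not depend on $x$ and are $O(R^{-A})$. For $x\ge 1$ and $0\le j\le4$,
\[
D_x^jE(x)\ll x^{j-5/2}R^{1-k}(xR)^\eps .
\]
\end{lemma}

\begin{proof}
Let $Z=xR$. We first prove the case $j=0$, for all $x\ge\frac12$, and may assume that $Z$ is large. Consider the term of $\Phi$ with the upper sign, and split it smoothly into dyadic boxes $\xi\asymp\Xi$, $\eta\asymp\mathrm H$. By negligible we mean $O(Z^{-A})$.

\emph{Localization.} The boxes with $\max(\Xi,\mathrm H)>Z^\eps$ are negligible. By \eqref{eq:F} and \eqref{eq:Ktriv}, those with $\Xi\le Z^\eps/(Rx^3)$ contribute
\[
\ll x^{k-1}\,zx^3\,(Rx^3)^{-k}Z^\eps\ll x^{2-2k}R^{1-k}Z^\eps,
\]
which is acceptable. In the other boxes apply \eqref{eq:nonstat} in $\xi$, with $V=1+x\sqrt\Xi\,Z^\eps$. This shows that they are negligible unless $R\le\Xi^{1/2}Z^\eps$. If $R>Z^\eps$ no box is left, and terms with coefficients $O(R^{-A})$ are negligible as well. So we may assume that
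\[
R\le x^\eps,\qquad x^{-\eps}\le\Xi\le x^\eps .
\]

Now $K_{\al}^{g,m}(zx^3\xi)\ll x^{1/2+\eps}$ by \eqref{eq:Kasymp}. A box therefore contributes $\ll x^{2+\eps}\mathrm H^{(k+1)/2-\eps}$, and those with $\mathrm H\le x^{-5/3}$ give $O(x^{-3+\eps})$ in total.

The boxes with $x^{-5/3}<\mathrm H\le x^{-\eps}$ are negligible, provided that this $\eps$ is a large multiple of the previous ones. If $n\ne0$, this follows from \eqref{eq:nonstat} in $\eta$, with $V=1+x^{1+\eps}\sqrt{\mathrm H}$. If $n=0$, the kernel in $\eta$ does not oscillate. The phases of $F_x^+$ are $x(\sqrt\xi\pm\sqrt\eta)^2$, and applying $D_\eta$ to them gives a quantity of size $x\sqrt{\Xi\mathrm H}\ge x^{1/6-\eps}$. So we may integrate by parts repeatedly.

\emph{Stationary phase.} We are left with $x^{-\eps}\le\xi,\eta\le x^\eps$. Insert \eqref{eq:Kasymp} and the asymptotic expansion of $J_{k-1}$, which begins
\begin{equation}\label{eq:Jasymp}
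i^{-k}J_{k-1}(v)\sim(2\pi v)^{-1/2}\big((-1)^ke^{i\pi/4}e^{iv}+e^{-i\pi/4}e^{-iv}\big).
\end{equation}
Put $s=\sqrt\xi$, and put $t=\sqrt\eta$ in the term with $e^{iv}$ and $t=-\sqrt\eta$ in the term with $e^{-iv}$. The oscillating factor is then $e(x\Psi(s,t))$, where, with real cube roots,
\[
\Psi(s,t)=(s+t)^2-3(zms^2)^{1/3}-3(znt^2)^{1/3}.
\]
Each derivative of $\Psi$ or of the amplitude costs at most $x^\eps$. With $\Delta=s+t$ we have
\begin{equation}\label{eq:crit}
zm=s(\Delta-\tfrac12\Psi_s)^3,\qquad zn=t(\Delta-\tfrac12\Psi_t)^3 .
\end{equation}

Suppose that $|\nabla\Psi|$ is less than a sufficiently large power of $x^{-\eps}$ at some point. Since $z|m|\ge1$, the first equation gives $|\Delta|\gg x^{-\eps}$. The second then gives $n\ne0$, and their sum gives $r>0$. So the integral is negligible unless $n\ne0$ and $r>0$. In that case there is exactly one critical point with $s>0$, namely
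\[
\Delta=\sgn(m)(zr)^{1/4},\qquad s=zm/\Delta^3,\qquad t=zn/\Delta^3 .
\]
By \eqref{eq:crit} we have $|\nabla\Psi|\gg x^{-\eps}\min(1,d)$, where $d$ is the distance to this point. Restoring some negligible boxes, we may assume that our cutoff equals $1$ near it. At the critical point,
\[
\Psi=-2\sqrt{zr},\qquad \Psi''=\begin{pmatrix}2+\frac{2\Delta}{3s}&2\\2&2+\frac{2\Delta}{3t}\end{pmatrix},\qquad\det\Psi''=\frac{16\Delta^2}{9st}.
\]

The amplitude is $x^{2\delta}x^{-1/2}x^{1/2-[\al]}x^{1/2+[\bb]}=x^{1/2}$ times an asymptotic series in $1/x$. The method of stationary phase \cite[Theorems 7.7.1 and 7.7.5]{Ho} gives
\[
e^{-iX}(\kappa_0x^{-1/2}+\kappa_1x^{-3/2})+O(x^{-5/2+\eps}).
\]
Here $\kappa_0$ and $\kappa_1$ do not depend on $x$. They are linear combinations, with coefficients $R^{O(1)}$, of derivatives of $W_{\al}(s^2)W_{-\bb}(t^2)$ at the critical point. There $s\gg R^{1/4}$, so $\kappa_0,\kappa_1\ll R^{-A}$.

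\emph{The leading coefficient.} The constant phase in $\kappa_0$ has three sources. The two constants from \eqref{eq:Kasymp} have a real product. If $t>0$, then \eqref{eq:Jasymp} gives $\pm e^{i\pi/4}$, and the Hessian is definite and gives $i$. If $t<0$, then \eqref{eq:Jasymp} gives $e^{-i\pi/4}$, and the Hessian is indefinite and gives $1$. In both cases the phase is $\pm e^{-i\pi/4}$.

In the term of $\Phi$ with the lower sign, all these phases and $e^{-iX}$ are conjugated, and the other factors are unchanged. The two leading terms thus add up to a multiple of $X^{-1/2}\cos(X+\frac\pi4)$. This is also the leading term of a multiple of $J_9(X)$, and the case $j=0$ follows.

Finally, \eqref{eq:F} and \eqref{eq:Ktriv} give $D_x^jE\ll x^jZ^{O(1)}$ for every $j$, with an exponent $O(1)$ independent of $j$. On each dyadic interval we interpolate between this bound for large $j$ and the case $j=0$, by the Landau--Kolmogorov inequality. This gives the bounds for $1\le j\le4$.
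\end{proof}

\subsection{The Kuznetsov formula}
Let $\varphi$ be smooth and compactly supported in $(0,\infty)$. Let $\ell\ge1$ and $r\neq 0$, and let $\pm$ be the sign of $r$. The Kuznetsov formula of level one \cite[Theorem 1]{DI} has the form
\begin{multline}\label{eq:kuz}
\sum_{c\ge1}\frac{S(\ell,r;c)}c\varphi\Big(\frac{4\pi\sqrt{\ell|r|}}c\Big)=\sum_{u\in\mathcal B}\omega_u^\pm\lambda_u(\ell)\lambda_u(|r|)\varphi^\pm(u)\\
+\omega^\pm\int_{-\infty}^\infty\frac{\tau_t(\ell)\tau_t(|r|)}{|\zeta(1+2it)|^2}\varphi^\pm(t)\,dt .
\end{multline}
Here $\omega^\pm$ are absolute constants, and $\sum_{t_u\le T}|\omega_u^\pm|\ll T^2$ by \cite[Theorem 2]{DI}. The transforms $\varphi^+(t)$ and $\varphi^-(t)$ are the integrals of $\varphi(X)\,dX/X$ against
\[
\int_0^\infty\cos(X\cosh v)\cos(2tv)\,dv\quad\text{and}\quad\int_0^\infty\cos(X\sinh v)\cos(2tv)\,dv
\]
respectively. For a Maass form $\varphi^\pm(u)=\varphi^\pm(t_u)$. For a holomorphic form $\varphi^-(u)=0$, and $\varphi^+(u)$ has the kernel $J_{t_u-1}(X)=\frac1\pi\int_0^\pi\cos((t_u-1)v-X\sin v)\,dv$.

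These kernels are eigenfunctions of $\mathcal L=D_X^2\pm X^2$, with eigenvalue $-4t^2$ or $(t_u-1)^2$. The operator $\mathcal L$ is symmetric for $dX/X$. Put
\[
\|\varphi\|_{\rm d}=\sum_u|\omega_u^\pm\varphi^\pm(u)|\,t_u^\varrho,\qquad\|\varphi\|_{\rm c}=\int_{-\infty}^\infty|\varphi^\pm(t)|(1+|t|)^{1/2+\varrho}dt .
\]

\begin{lemma}\label{lem:norms}
Let $\varphi$ be supported in $X\asymp Y$.
\begin{enumerate}
\item[(a)] If $D_X^j\varphi\ll1$ for all $j$, then $\|\varphi\|_{\rm d}\ll(1+Y)(Y+Y^{-1})^\eps$ and $\|\varphi\|_{\rm c}\ll(1+Y)^{1/2}(Y+Y^{-1})^\eps$.
\item[(b)] If $Y,U\gg1$, $\varphi\ll1$ and $\mathcal L^2\varphi\ll U^2$, then $\|\varphi\|_{\rm d}+\|\varphi\|_{\rm c}\ll U^{1+\eps}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Integrate over $X$ first. The inner integral is $\ll(1+Y|h(v)|)^{-2}$, where $h$ is $\cosh$, $\sinh$ or $\sin$. So every transform is $\ll(1+|\log Y|)/(1+Y)$. The same applies to $(1+Y)^{-4}\mathcal L^2\varphi$, which gains a factor $(1+Y)^4t^{-4}$ at the parameter $t$. Summation gives the claim.

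(b) For $X\gg1$ the kernels are bounded uniformly in the parameter, by van der Corput's lemma. Hence every transform is $\ll\min(1,U^2t^{-4})$.
\end{proof}

\subsection{Summing the dual terms}
For $0\le a\le1$, summing over $x_0=1,\frac12,\frac14,\dots$, we have
\begin{equation}\label{eq:dyadic}
\sum_{x_0}\frac{x_0^{k-1}}M\frac{Rx_0^3}{(1+Rx_0^3)^k}(1+x_0\sqrt R)^a\Big(\frac R{x_0}\Big)^\eps\ll\frac1MR^{-\frac{k-1}3+\frac a6+\eps},
\end{equation}
because the sum is dominated by $x_0\asymp R^{-1/3}$. There are $O(M)$ pairs $(m,n)$ with a given $M$. Since $k\ge5$ and $\theta<1/6$, it follows that
\begin{equation}\label{eq:gmn}
\sum_{g\ge1}\frac1g\sum_{(m,n)\ne(0,0)}M^{\theta-1}R^{-\frac{k-1}3+\frac a6+\eps}\ll y^{-\frac{2(k-1)}3+\frac a3+\eps}.
\end{equation}
For fixed $\ell$, Weil's bound estimates the sum of $|S(\ell,r;c)|/c$ over $x\asymp x_0$ by $O(x_0^{-1/2-\eps})$. This has the same effect in \eqref{eq:dyadic} as taking $a=1$. So \eqref{eq:K1} converges absolutely, by Lemmas \ref{lem:small} and \ref{lem:large}, and we may sum over $c$ first.

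If $r>0$, we first subtract $\kappa J_9(X)$ from $\Phi(x)$, for all $x>0$. There are no cusp forms of weight $10$ and level one, so Petersson's formula gives
\[
\sum_{c\ge1}\frac{S(\ell,r;c)}cJ_9\Big(\frac{4\pi\sqrt{\ell r}}c\Big)=\frac{\mathbf 1_{r=\ell}}{2\pi}.
\]
As $\kappa\ll R^{-A}$, the subtracted terms contribute $O((\ell y)^{-A})$ to \eqref{eq:K1}. We split what remains smoothly into pieces supported in $[x_0/2,2x_0]$, where $x_0\in2^{\mathbb Z}$.

\emph{Case 1: $r\ne0$.} We apply \eqref{eq:kuz} to each piece. Here $x_0\ll Y\ll x_0\sqrt R$.

For $x_0\le1$ we use Lemma \ref{lem:small} and Lemma \ref{lem:norms}(a). The norms $\|\cdot\|_{\rm d}$ of the pieces of $\Phi$ add up to at most \eqref{eq:dyadic} with $a=1$. The norms $\|\cdot\|_{\rm c}$ add up to at most \eqref{eq:dyadic} with $a=\frac12$. The pieces of $\kappa J_9$ add $O(R^{-A})$.

For $x_0\ge2$ we use Lemma \ref{lem:large} and Lemma \ref{lem:norms}(b). For $E$ we take $U=x_0^2R$, and both norms are $\ll x_0^{-1/2+\eps}R^{2-k+\eps}$. For the terms with $\kappa_\pm$ we may take $U=Y$, because
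\[
(D_X^2+X^2)(e^{\pm iX}h)=e^{\pm iX}\big(D_X^2h\pm iX(2D_X+1)h\big).
\]
Their norms are $\ll R^{-A}x_0^{-1/2+\eps}$. The sum over $x_0$ is $O(R^{2-k+\eps})$, which is smaller than the right side of \eqref{eq:dyadic} with $a=0$.

\emph{Case 2: $r=0$.} For each piece $\varphi(x)$, Mellin inversion gives
\[
\sum_{c\ge1}\frac{S(\ell,0;c)}c\varphi\Big(\frac{\sqrt{\ell/z}}c\Big)=\frac1\pi\int_{-\infty}^\infty\frac{\tilde\varphi(-2it)z^{-it}}{\zeta(1+2it)}\tau_t(\ell)\,dt .
\]
If $D_x^j\varphi\ll B(1+x_0)^j$ for $j\le2$, then $\int|\tilde\varphi(-2it)|(1+|t|)^{1/2+\varrho}dt\ll B(1+x_0)^{3/2+\varrho}$. By Lemmas \ref{lem:small} and \ref{lem:large}, the sum of these integrals over all pieces is bounded by the right side of \eqref{eq:dyadic} with $a=0$.

We define $b_u(y)$ and $b(t;y)$ by collecting the coefficients of $\lambda_u(\ell)$ and $\tau_t(\ell)$. We have $\lambda_u(|r|),\tau_t(|r|)\ll M^{\theta+\eps}$ and $1/\zeta(1+2it)\ll\log(2+|t|)$. So \eqref{eq:gmn} with $a=1$ and with $a=\frac12$ gives the two bounds in the proposition. \qed

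\section{Conclusion of the proof of Theorems \ref{thm:main} and \ref{thm:shift}}\label{sec:concl}

By Lemmas \ref{lem:petersson} and \ref{lem:drop}, $I(\al,\bb)=I_0(\al,\bb)+I_1(\al,\bb)+O(q^{-3/2})$. Here $I_0$ is the contribution of $\mathscr D$ and $\K_0$, and $I_1$ is that of $\K_1$.

Take the shifts to be generic. By Lemma \ref{lem:diag} and Proposition \ref{prop:polar},
\[
I_0(\al,\bb)=\frac1{2\pi i}\int_{(3/4)}\mathcal U_{\al,\bb}(s)\frac{ds}s+O(q^{-2}),
\]
where $\mathcal U_{\al,\bb}(s)$ is the sum of $T(q;\pi(\al+s,\bb-s))$ over the identity and the nine $\pi_{ij}$. Each term contains $q^{\delta'}/\zeta(3+2\delta')$, where $\delta'=\delta+3s$ or $\delta'=\delta-\alpha_i+\beta_j+s$. We move its contour to the line $\tRe\delta'=-1$, crossing no zero of $\zeta(3+2\delta')$. The factor $\mathcal G$ is holomorphic and decays exponentially in this strip. So the new integral has the form $q^{-1}\int h(t)q^{it}dt$, with $h$ integrable and independent of $q$.

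All the poles crossed lie inside the circle $|s|=10\varrho$. The ten terms of $\mathcal U_{\bb,\al}(-s)$ are the terms of $\mathcal T(q;\al+s,\bb-s)$ that are missing from $\mathcal U_{\al,\bb}(s)$. Hence the residues from $I_0(\al,\bb)+I_0(\bb,\al)$ add up to
\[
\frac1{2\pi i}\oint_{|s|=10\varrho}\mathcal T(q;\al+s,\bb-s)\frac{ds}s=\mathcal T(q;\al,\bb).
\]
The resulting expansion of $I_0(\al,\bb)+I_0(\bb,\al)$ extends to $\mathbb D$ by Cauchy's formula.

In $I_1$ we put $N=q^{3/2}/y$ and apply Proposition \ref{prop:dual} with $\ell=q\nu$ and with $\nu^{3/2}y$ in place of $y$. We may replace $\lambda_u(q\nu)$ by $\lambda_u(q)\lambda_u(\nu)$, and likewise for $\tau_t$. This affects only the terms with $q\mid\nu$, which contribute $O(q^{-2})$. The cusp forms then give
\begin{equation}\label{eq:au}
\frac1q\sum_u\lambda_u(q)\int_1^\infty a_u(y)\frac{dy}y,\qquad a_u(y)=2\pi\sum_{\nu\ge1}\frac{\lambda_u(\nu)}{\nu^{1+\delta}}\,b_u(\nu^{3/2}y),
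\end{equation}
and $\sum_u|a_u(y)|t_u^\varrho\ll y^{-2}$. Since $\tau_t(q)=q^{it}+q^{-it}$, the continuous part again has the form $q^{-1}\int h(t)q^{it}dt$. Adding the same terms for $I_1(\bb,\al)$, we obtain Theorem \ref{thm:shift}.

By the Riemann--Lebesgue lemma, the integral in Theorem \ref{thm:shift} tends to $0$ as $q\to\infty$. Theorem \ref{thm:main} now follows from the next lemma, which also shows that the $C_u(\al,\bb)$ are uniquely determined.

\begin{lemma}\label{lem:meansq}
If $\sum_u|c_u|t_u^\varrho<\infty$, then
\[
\lim_{Q\to\infty}\frac1{\pi(Q)}\sum_{q\le Q}\Big|\sum_uc_u\lambda_u(q)\Big|^2=\sum_u|c_u|^2 .
\]
\end{lemma}

\begin{proof}
For a finite sum this is the prime number theorem for Rankin--Selberg $L$-functions \cite{LY}. By Minkowski's inequality it is then enough to show that $\sum_{q\le Q}\lambda_u(q)^2\ll t_u^{2\varrho}\pi(Q)$, uniformly in $u$. For holomorphic forms this follows from Deligne's bound.

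For Maass forms, \cite[Theorem 2.4]{ST} gives $\sum_{x<q\le 2x}\lambda_u(q)^2\log q\ll x$ for $x\ge t_u^B$, where $B$ is an absolute constant. For $x\le t_u^B$ we use the bound $\sum_{n\le x}\lambda_u(n)^2\ll t_u^\varrho x$ of Iwaniec \cite{Iw}, together with $\log x\ll t_u^\varrho$.
\end{proof}

\section{Proof of Theorem \ref{thm:omega}}\label{sec:omega}

In this section $W$, $\mu_{c,d}$, $\K$, $b_u$ and $a_u$ refer to the shifts $\al=\bb=0$ unless we say otherwise.

\begin{lemma}\label{lem:nonzero}
For every sufficiently large $y$ there is $u\in\mathcal B$ with $b_u(y)\ne0$.
\end{lemma}

\begin{proof}
Let $p=3$ if $k$ is odd and $p=5$ if $k$ is even. Let $\psi$ be the quadratic character modulo $p$, so that $\psi(-1)=(-1)^k$. Write $y=L^{3/2}$. For a fixed smooth $w\ge0$ with non-empty compact support in $(0,\infty)$, consider
\[
\Sigma(L)=\sum_{\ell\ge1}\psi(\ell)w\Big(\frac\ell L\Big)\,\ell\,\K_1\big(\ell,(\ell/L)^{3/2}\big).
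\]
The convexity bound for $L(s,\psi)$ gives $\sum_\ell\psi(\ell)\tau_t(\ell)w(\ell/L)\ll L^{1/2}(1+|t|)^{1/2}$. If all $b_u(y)$ vanish, Proposition \ref{prop:dual} therefore yields $\Sigma(L)\ll L^{7/4-k+\eps}$. We show that in fact $|\Sigma(L)|\gg L^{2-k}$ for a suitable $w$.

Let $N$ lie in a fixed compact subset of $(0,\infty)$. Replacing the exponential and the Bessel function in \eqref{eq:K} by their leading terms at $0$, we get
\[
\ell^k\K(\ell,N)=\frac{(2\pi)^k}{(k-1)!}\sum_\pm i^{\mp k}\sum_{c\ge1}\frac1{c^k}\sum_{\substack{d_1,d_2\bmod c\\ d_1+d_2\equiv\mp\ell}}G_c(d_1)G_c(d_2)+O\Big(\frac1\ell\Big),
\]
where $G_c(d)=\int\xi^{(k-1)/2}W(\xi/N)\,d\mu_{c,d}(\xi)$. The series over $c$ converges uniformly, and each term is periodic in $\ell$ and continuous in $N$. After multiplication by $\psi(\ell)$, the mean value over $\ell$ of the main term is $2(2\pi i)^kV(N)/(k-1)!$, where
\[
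V(N)=\sum_{p\mid c}\frac1{c^{k+1}}\sum_{d_1,d_2\bmod c}\psi(d_1+d_2)G_c(d_1)G_c(d_2).
\]
In the same way, $\ell^k\K_0(\ell,N)$ is a uniformly convergent series in the Ramanujan sums $S(\ell,0;c)$, up to $O(1/\ell)$. Each $\psi(\ell)S(\ell,0;c)$ has mean value zero. Hence
\begin{equation}\label{eq:limit}
\lim_{L\to\infty}L^{k-2}\Sigma(L)=\frac{2(2\pi i)^k}{(k-1)!}\int_0^\infty w(v)v^{1-k}V(v^{3/2})\,dv .
\end{equation}

By Stirling's formula, $W(\xi)$ is asymptotic to a positive multiple of $\xi^{k/2-1/3}\exp(-6\pi\xi^{1/3})$ as $\xi\to\infty$. So as $N\to0$ the term $a=m=1$ dominates in \eqref{eq:mu}, uniformly in $c$ and $d$, and
\[
\frac{V(N)}{W(1/N)^2}\longrightarrow V_0=\sum_{p\mid c}\frac1{c^{k+1}}\ \sumstar_{d_1,d_2\bmod c}\psi(d_1+d_2)\,e\Big(\frac{\bar d_1+\bar d_2}c\Big).
\]
For $c=p$, put $x=\bar d_1$ and $h=\bar d_1+\bar d_2$. The inner sum becomes
\[
\sum_{h\bmod p}\psi(h)e(h/p)\sum_{x\bmod p}\psi(x(h-x))=-\psi(-1)\tau(\psi),
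\]
where $\tau(\psi)$ is the Gauss sum. So this term has absolute value $p^{-k-1/2}$. The other terms add up to at most $p^{1-k}(\zeta(k-1)-1)$. Since $5^{3/2}(\zeta(4)-1)<1$, we have $V_0\ne0$. The limit \eqref{eq:limit} is therefore non-zero if $w$ is supported close enough to $0$.
\end{proof}

We have $W_{\bs}(\xi)=\xi^sW(\xi)$, $A_{\bs}(a,m)=(a^2m)^{-s}A_0(a,m)$ and $K_{\bs}^{g,0}(v)=g^{2s}v^{-s}K_0^{g,0}(v)$. So passing to the shifts $(\bs,-\bs)$, for which $\delta=3s$, multiplies both $\K(\ell,N)$ and $\K_0(\ell,N)$ by $N^{-2s}$. For these shifts Proposition \ref{prop:dual} thus holds with the coefficients $y^{2s}b_u(y)$. By \eqref{eq:au} and the uniqueness of the $C_u$,
\[
C_u(\bs,-\bs)=\int_1^\infty a_u(y)(y^{2s}+y^{-2s})\frac{dy}y .
\]

The right side is holomorphic for $|\tRe s|<1$. Suppose that it vanishes identically. On the imaginary axis it is a cosine transform, so $a_u(y)=0$ for almost all $y\ge1$. Inverting \eqref{eq:au} with the Dirichlet inverse of $\lambda_u$, we get $b_u(y)=0$ for almost all $y\ge1$. As $\mathcal B$ is countable, Lemma \ref{lem:nonzero} shows that this cannot happen for every $u$.

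So there are $u_0\in\mathcal B$ and $s_0>0$ such that $C_{u_0}(\bs,-\bs)\ne0$ for $0<|s|<s_0$. The first assertion of the theorem follows from Theorem \ref{thm:shift} and Lemma \ref{lem:meansq}.

For the second, choose $j$ such that the $j$-th derivative of $C_{u_0}(\bs,-\bs)$ at $s=0$ is non-zero. Apply Cauchy's formula on $|s|=\varrho$ to Theorem \ref{thm:shift}, and then use Lemma \ref{lem:meansq}. This shows that $q\,\partial_s^j\mathcal E(q,0)$ does not tend to $0$. But a bound $\mathcal E(q,s)\ll q^{-\gamma}$ on $|s|=1/\log q$ gives $\partial_s^j\mathcal E(q,0)\ll q^{-\gamma}(\log q)^j$. Hence $\gamma\le1$. \qed

\appendix
\section{Voronoi summation}\label{sec:voronoi}

For cusp forms on $GL(3)$ the formula below is due to Miller and Schmid \cite{MS}. Versions for the triple divisor function were given by Ivi\'c \cite{Iv} and, with shifts, by Fazzari \cite{Fa}. We need both indices of $A_{\al}$ and an exact expression for the polar term, so we include a proof. Like K{\i}ral and Zhou \cite{KZ}, we derive the formula from the functional equations of multiplicative twists.

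Let $\psi$ be a primitive character modulo $c^*$ with $\psi(-1)=(-1)^\iota$, where $\iota\in\{0,1\}$. Then $L(s,\psi)=\tau(\psi)(c^*)^{-s}\mathcal X_\iota(s)L(1-s,\bar\psi)$, with
\[
\mathcal X_\iota(s)=(2\pi)^{s-1}\Gamma(1-s)\big(e^{i\pi(s-1)/2}+(-1)^\iota e^{-i\pi(s-1)/2}\big).
\]
Put $\gamma_\iota(s)=\prod_j\mathcal X_\iota(s+\alpha_j)$ and $\gamma_\pm=\frac12(\gamma_0\pm\gamma_1)$. For $v>0$ let
\[
K_{\al}(\pm v)=\frac1{2\pi i}\int_{(2/5)}\gamma_\pm(\tfrac12+s)v^s\,ds .
\]
Let
\[
Z_1(\al)=\zeta(1+\alpha_2-\alpha_1)\zeta(1+\alpha_3-\alpha_1),\qquad\sigma_1(g;\al)=\sum_{g_2g_3=g}g_2^{\alpha_1+\alpha_2}g_3^{\alpha_1+\alpha_3},
\]
and define $Z_j$ and $\sigma_j$ for $j=2,3$ by symmetry. Finally, for $m\ne0$ put
\begin{equation}\label{eq:K0}
K_{\al}^{g,m}(v)=\frac{A_{-\al}(g,|m|)}{\sqrt{|m|}}K_{\al}(mv),\qquad K_{\al}^{g,0}(v)=\sum_{j=1}^3Z_j(\al)\sigma_j(g;\al)v^{\frac12-\alpha_j}.
\end{equation}
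The last sum is symmetric in $\al$ and has at most simple poles along $\alpha_i=\alpha_j$. It is therefore holomorphic.

\begin{thm}\label{thm:voronoi}
Let $c\ge1$ and $h\in\mathbb Z$, and put $g=(h,c)$. If $D_\xi^j\varphi(\xi)\ll\xi^2(1+\xi)^{-A}$ for all $j$ and $A$, then
\[
\sum_{d\bmod c}e\Big(\frac{dh}c\Big)\int\varphi\,d\mu^{\al}_{c,d}=c^{\frac12-[\al]}\sum_{m\in\mathbb Z}e\Big(\frac{m\,\overline{h/g}}{c/g}\Big)\int_0^\infty\varphi(\xi)K_{\al}^{g,m}\Big(\frac{g^2\xi}{c^3}\Big)\frac{d\xi}\xi .
\]
\end{thm}

\begin{proof}
We may assume that the $\alpha_j$ are distinct. Put
\[
\mathcal D_{\al}(s;d)=\int\xi^{1/2-s}d\mu_{c,d}^{\al}(\xi),\qquad\hat{\mathcal D}_{\al}(s;h)=\sum_{d\bmod c}e(dh/c)\mathcal D_{\al}(s;d).
\]
We show that $\hat{\mathcal D}_{\al}$ continues meromorphically, with polynomial growth and only simple poles at the points $1-\alpha_j$, and that
\begin{align}
\hat{\mathcal D}_{\al}(s;h)&=c^{2-3s-[\al]}\sum_\pm\gamma_\pm(s)\mathcal D_{-\al}(1-s;\pm h),\label{eq:FE}\\
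\operatorname*{Res}_{s=1-\alpha_1}\hat{\mathcal D}_{\al}(s;h)&=Z_1(\al)\,c^{3\alpha_1-1-[\al]}g^{1-2\alpha_1}\sigma_1(g;\al).\label{eq:res}
\end{align}
The theorem then follows on moving the contour in $\frac1{2\pi i}\int_{(2)}\tilde\varphi(s)\hat{\mathcal D}_{\al}(\frac12+s;h)\,ds$ to $\tRe s=-1$.

For $c=c^*uv$ and $\psi$ primitive modulo $c^*$, let $\psi_u(d)=\mathbf 1_{u\mid d}\,\psi(d/u)$. These functions span all functions on $\mathbb Z/c\mathbb Z$, and
\begin{equation}\label{eq:FT}
\sum_{h\bmod c}\bar\psi_v(h)e(dh/c)=u\,\tau(\bar\psi)\psi_u(d).
\end{equation}
Sort the classes $d$ by $a=(c,d)$ and evaluate the imprimitive Gauss sums. This gives
\[
\sum_d\psi_u(d)\mathcal D_{\al}(s;d)=\tau(\bar\psi)\sum_{\substack{abb'=uv\\u\mid a}}\ \sum_{b\mid m}\frac{ab\,A_{\al}(a,m)}{(a^2m)^s}\,\psi\Big(\frac au\Big)\psi\Big(\frac mb\Big)\mu(b')\bar\psi(b').
\]

The double sum is an Euler product. Let $p^n\|uv$ and $p^l\|u$, and let $x=(p^{-s-\alpha_j})_{j\le 3}$. We set $s_\lambda=0$ unless $\lambda_1\ge\lambda_2\ge\lambda_3$. If $p\mid c^*$, the factor at $p$ is $p^ns_{(n,l,0)}(x)$. Otherwise it is $p^n\bar\psi(p)^{n+l}(P_{n,l}-p^{-1}P_{n-1,l})(\psi(p)x)$, where
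\[
P_{n,l}(x)=\sum_{\lambda_1\ge n\ge\lambda_2\ge l}s_{(\lambda_1,\lambda_2,0)}(x)=\frac{s_{(n,l,0)}(x)-s_{(n,l,1)}(x)}{(1-x_1)(1-x_2)(1-x_3)}
\]
by Pieri's rule. Hence
\begin{equation}\label{eq:twist}
\sum_d\psi_u(d)\mathcal D_{\al}(s;d)=\tau(\bar\psi)\,uv\prod_{j=1}^3L(s+\alpha_j,\psi)\prod_{p\mid uv}Q_{n,l}(x,\psi),
\end{equation}
where in both cases
\[
Q_{n,l}(x,\psi)=s_{(n,l,0)}(x)-\psi(p)s_{(n,l,1)}(x)-\frac{\bar\psi(p)}ps_{(n-1,l,0)}(x)+\frac{|\psi(p)|^2}ps_{(n-1,l,1)}(x).
\]
This gives the continuation.

Replacing $(s,\al)$ by $(1-s,-\al)$ replaces $x$ by $x^*=(1/(px_j))_{j\le3}$, and
\[
s_\lambda(x^*)=p^{-\lambda_1-\lambda_2-\lambda_3}(x_1x_2x_3)^{-n}s_{(n-\lambda_3,n-\lambda_2,n-\lambda_1)}(x).
\]
It follows that
\begin{equation}\label{eq:Qdual}
Q_{n,n-l}(x^*,\bar\psi)=p^{l-2n}(x_1x_2x_3)^{-n}Q_{n,l}(x,\psi).
\end{equation}
Combine \eqref{eq:FT}, \eqref{eq:twist} and \eqref{eq:Qdual} with the functional equation of $L(s,\psi)$ and the relation $\tau(\psi)^2\tau(\bar\psi)^2=(c^*)^2$. We obtain
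\[
\sum_h\bar\psi_v(h)\hat{\mathcal D}_{\al}(s;h)=c^{2-3s-[\al]}\gamma_\iota(s)\sum_h\bar\psi_v(h)\mathcal D_{-\al}(1-s;h),
\]
which proves \eqref{eq:FE}.

Both sides of \eqref{eq:res} are orthogonal to $\psi_v$ when $c^*>1$. When $c^*=1$, the same three formulae show that the sum of the left side over the multiples $h$ of $v$ is
\[
Z_1(\al)\,c^{3\alpha_1-1-[\al]}\prod_{p\mid c}p^nQ_{n,n-l}(x^*,1),\qquad x^*=(1,p^{\alpha_2-\alpha_1},p^{\alpha_3-\alpha_1}).
\]
By the branching rule, $(s_{(n,l,0)}-s_{(n,l,1)})(x^*)=\sum_{i=l}^np^{-2i\alpha_1}\sigma_1(p^i;\al)$. Therefore
\[
p^nQ_{n,n-l}(x^*,1)=\sum_{i=n-l}^n\phi(p^{n-i})\,p^{i(1-2\alpha_1)}\sigma_1(p^i;\al).
\]
The product of these factors is the sum of $g^{1-2\alpha_1}\sigma_1(g;\al)$ over the same classes $h$. This proves \eqref{eq:res}.
\end{proof}

We end with the properties of $K_{\al}$ used in Section \ref{sec:dual}.

\begin{lemma}\label{lem:kernel}
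We have $K_{\al}(v)\ll|v|^{1/2-\eps}$ for $|v|\le1$. As $v\to\pm\infty$ there is an asymptotic expansion
\begin{equation}\label{eq:Kasymp}
K_{\al}(v)\sim\frac{\mp i}{\sqrt3}\,|v|^{\frac16-\frac{[\al]}3}e(-3v^{1/3})\Big(1+\sum_{j\ge1}k_j^\pm(\al)|v|^{-j/3}\Big).
\end{equation}
For $v>0$, for $\varphi$ as in Theorem \ref{thm:voronoi}, and for any $\sigma\le\frac12-\eps$ in the half-plane where $\tilde\varphi$ is holomorphic and rapidly decreasing,
\begin{equation}\label{eq:mellinK}
\int_0^\infty\varphi(\xi)K_{\al}(\pm v\xi)\frac{d\xi}\xi=\frac1{2\pi i}\int_{(\sigma)}\tilde\varphi(s)\gamma_\pm(\tfrac12+s)v^s\,ds .
\end{equation}
If $\varphi$ is supported in $\xi\asymp\Xi$ and $D_\xi^j\varphi\ll V^j$ for all $j$, with $V\ge1$, then this integral is
\begin{equation}\label{eq:nonstat}
\ll V^{1+\eps}\Big(\frac{V^3}{v\Xi}\Big)^A .
\end{equation}
\end{lemma}

\begin{proof}
The function $\gamma_\pm(\frac12+s)$ is holomorphic for $\sigma=\tRe s\le\frac12-\eps$, and is $\ll(1+|s|)^{-3\sigma+\eps}$ on vertical lines. All claims except \eqref{eq:Kasymp} follow by shifting contours.

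The expansion is obtained as in \cite[Lemma 3]{Iv}. Put $w=\frac12-3s-[\al]$. By Stirling's formula, up to exponentially small terms, $\gamma_\pm(\frac12+s)$ has an asymptotic expansion in the functions $(\pm6\pi i)^{j-w}\Gamma(w-j)$ with $j\ge0$. The first coefficient is $\mp i\sqrt3$. Since
\[
\int_0^\infty e(\mp3v^{1/3})v^{w/3}\frac{dv}v=3(\pm6\pi i)^{-w}\Gamma(w),
\]
termwise Mellin inversion gives \eqref{eq:Kasymp}.
\end{proof}

\end{document}
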